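\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\bA}{\overline{A}}
\newcommand{\bD}{\overline{D}}
\newcommand{\bJ}{\overline{J}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NS}{NS}
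\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Disc}{Disc}

\title{\textbf{Compactified intermediate Jacobians of Fano threefolds\\
and Pfaffian representations of singular cubics}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We extend the family of intermediate Jacobians of smooth Fano threefolds to a
canonical flat projective family over all Gorenstein terminal Fano threefolds
and all Fano complete intersections of dimension three with canonical
singularities. No modification of the base is needed. For a cubic threefold with
canonical singularities, the GIT quotient of its Pfaffian representations is the
complement of an ample divisor in the degree two version of this family. We prove
that these cubics form the largest open set over which the Pfaffian map is flat.
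\end{abstract}

\section{Introduction}

Let $X\subset\PP^4$ be a complex cubic threefold with equation $F$. A Pfaffian
representation of $X$ is a skew-symmetric $6\times6$ matrix $M$ of linear forms
with $\Pf(M)=F$. If $X$ is smooth, the congruence classes of such matrices
correspond to the instanton bundles of charge two, and they form an open subset
of the intermediate Jacobian $J(X)$ \cite{MT,IMar,Be2}. Their compactification by
semistable sheaves is a blow-up of $J(X)$ \cite{Dr}, and it is hard to control
when $X$ is singular. Comaschi \cite{Co1} classified the stable matrices with
vanishing Pfaffian in order to look for a better compactification, one that would
also exist for singular cubics. Behind her problem lies a question that makes
sense for every Fano threefold. Does a singular $X$ have a compactified
intermediate Jacobian, which depends only on $X$ and varies flatly with it?

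There are several partial answers for cubics. B\"ohning, von Bothmer and Buhr
\cite{BBB1,BBB2} built a projective family of spaces of Pfaffian representations
over all cubics. Its general fibre is again the blow-up of $J(X)$, and it yields
degenerations along a chosen one-parameter family. The period map to a toroidal
compactification of $\mathcal A_5$ is resolved in \cite{CGHL} by blowing up the
moduli space. Over the hyperplane sections of a fixed smooth cubic fourfold there
are hyper-K\"ahler compactifications \cite{LSV,Vo,Sa1,LPZ}, which in general are
not unique. Their fibres are understood, as compactified Prym varieties, when the
sections contain a very good line \cite{LSV,DuM}. This excludes, for instance,
the sections containing a plane or a cubic scroll \cite{MV}.

We answer the question for the following class. Here $\Omega_X$ is the sheaf of
K\"ahler differentials and $\rho(X)$ is the Picard number.

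\begin{defn}
A Fano threefold $X$ is \emph{admissible} if it is smoothable, has canonical
local complete intersection (lci) singularities, and satisfies
$h^1(X,\Omega_X)=\rho(X)$.
\end{defn}

All Gorenstein terminal Fano threefolds are admissible. So are all Fano complete
intersections of dimension three in projective space with canonical
singularities, isolated or not (Lemma \ref{examples}).

The paper is organized as follows. In Section \ref{prelim} we use the minimal
model program to attach a \emph{theta model} to a family of abelian varieties.
Such a model has no reason to be flat, and in Section \ref{flat} we give a
criterion for flatness. In Section \ref{fano} we verify the criterion and obtain
our main result.

\begin{thm}\label{main}
To every admissible Fano threefold $X$ there is canonically attached a connected
projective scheme $\bJ(X)$, equal to $J(X)$ if $X$ is smooth, with the following
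properties.
\begin{enumerate}
\item For every flat projective family $f:\cX\to T$ of admissible threefolds, the
schemes $\bJ(X_t)$ are the fibres of a flat projective morphism $p:\bJ\to T$. Its
formation commutes with every base change, and a multiple of the principal
polarization extends to a relatively ample line bundle.
\item The scheme $\bJ(X)$ is Gorenstein of pure dimension $h^2(X,\Omega_X)$, with
trivial dualizing sheaf. More precisely,
$\omega_{\bJ/T}\simeq p^*\det(R^2f_*\Omega_{\cX/T})^\vee$.
\item If $f$ is versal at every point, then $\bJ$ has canonical singularities.
\end{enumerate}
\end{thm}

The threefolds containing a fixed anticanonical K3 surface $S$ give an integrable
system. For smooth $S$ this is due to Iliev--Manivel \cite{IMan} and Markushevich
\cite{Mar}, after Donagi--Markman \cite{DM} and Beauville \cite{Be3}. Sacc\`a
\cite{Sa1,Sa2} and Liu--Liu--Xu \cite{LLX} showed how the minimal model program
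compactifies a single integrable system, and Lagrangian fibrations are
equidimensional by Matsushita \cite{Mat}. This does not prove Theorem \ref{main}:
a singular $X$ may contain only special surfaces $S$, and minimal models do not
commute with restriction to a special fibre. The new point is that the symplectic
volumes of these systems stay bounded as $S$ varies. The bound forces one global
model to restrict to a symplectic variety over \emph{every} $S$.

In Section \ref{canonical} we return to cubics. Let $V$ and $W$ be vector spaces
of dimensions $5$ and $6$, and consider
\[
\cM=V^*\otimes\textstyle\bigwedge^2W^*,\qquad \cP=\cM\git SL(W),\qquad
\Pf:\cP\to S^3V^*.
\]
Thus $\cP$ is the affine cone over the moduli space of \cite{Co1}. Let
$U\subset S^3V^*$ be the open set of cubics with canonical singularities. It
contains all cubics with isolated singularities and all GIT semistable cubics.
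For smooth $X$, let $J^2(X)$ be the torsor under $J(X)$ of one-cycles of degree
two, and let $D\subset J^2(X)$ be the divisor of sums of two lines.

\begin{thm}\label{pfaff}
The varieties $J^2(X)$ extend canonically to a flat projective family
$\bJ^2\to U$ satisfying (2) and (3) of Theorem \ref{main}. The closure $\bD$ of
$D$ is $\Q$-Cartier and relatively ample, and there is an isomorphism over $U$
\[
\Pf^{-1}(U)\simeq \bJ^2\setminus\bD .
\]
In particular, the GIT quotient of the Pfaffian representations of any cubic
threefold with canonical singularities is Gorenstein of pure dimension $5$.
\end{thm}

We do not determine the components of the special fibres, and we do not claim
that the Pfaffian representations meet all of them. In Section \ref{noncanonical}
we show that the hypothesis on the singularities is optimal.

\begin{thm}\label{sharp}
The set $U$ is the largest open subset of $S^3V^*$ over which
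$\Pf:\cP\to S^3V^*$ is flat. Over no larger open set does $\bJ^2$ have a normal
flat projective extension on which the closure of $D$ is $\Q$-Cartier and
relatively ample.
\end{thm}

In the appendix we restrict these families to the hyperplane sections of an
arbitrary smooth cubic fourfold. This gives symplectic models of the fibrations
of \cite{LSV,Vo} whose fibres depend only on the hyperplane section.

\section{Preliminaries}\label{prelim}

\subsection{Basics on canonical singularities}

We use the following standard facts.
\begin{enumerate}
\item[(C1)] Canonical singularities are rational, hence Cohen--Macaulay, and
Gorenstein canonical singularities are stable under small deformations
\cite{KM2}. On a variety with canonical singularities, a regular differential
form on the smooth locus extends regularly to any resolution \cite{GKKP}.

\item[(C2)] A vector field on the smooth locus of a normal variety lifts to its
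functorial resolution \cite[Cor.~4.7]{GKK}.

\item[(C3)] Let $Z$ be reduced and Gorenstein, and let $\alpha$ generate
$\omega_Z$. On the normalization, $\alpha$ has poles along the conductor, a
divisor that is empty only if $Z$ is normal. A meromorphic top form on a manifold
is holomorphic if it is locally $L^2$. So if $\alpha$ is $L^2$ on the smooth locus
of $Z$, then $Z$ is normal with canonical singularities.

\item[(C4)] Let $\cS\to B$ be a flat proper family of surfaces with Du Val
singularities over a smooth base. Over a small analytic neighbourhood of any point
of $B$ there is a proper surjective generically finite base change $B'\to B$, with
$B'$ smooth and connected, after which the family has a simultaneous crepant
resolution $\cS'\to B'$ \cite{Ar}.

\item[(C5)] If $\varphi:Z\to T$ is a surjective projective morphism of
quasi-projective varieties and $Z$ is smooth, then the sheaves
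$R^i\varphi_*\omega_Z$ are torsion free \cite{Ko}.
\end{enumerate}

\subsection{Theta models}\label{theta}

Let $T$ be a smooth quasi-projective variety and $T_0\subset T$ a dense open set.
Let $A\to T_0$ be a torsor under an abelian scheme, and let $D\subset A$ be an
effective relatively ample divisor containing no fibre.

By \cite[Thm.~1.1]{HX}, the family $A$ extends to a projective morphism
$r:A^{\min}\to T$, where $A^{\min}$ is $\Q$-factorial and terminal and
$K_{A^{\min}}$ is semiample over $T$. Let $\bD$ be the closure of $D$, and put
\[
\mathcal R=\bigoplus_{k\ge0}r_*\cO_{A^{\min}}(k\bD).
\]
Two terminal models with relatively nef canonical class are isomorphic in
codimension one \cite[Thm.~3.52]{KM2}. Hence $\mathcal R$ does not depend on the
choice of $A^{\min}$, and it commutes with smooth base change. It is therefore
also defined when $T$ is a smooth algebraic stack. If $\mathcal R$ is finitely
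generated, we call
\[
p:\bA=\Proj_T\mathcal R\to T
\]
the \emph{theta model} of $(A,D)$. It restricts to $A$ over $T_0$. Its existence
and its flatness can be checked on a smooth cover of $T$.

Suppose that $K_{A^{\min}}\sim0$. Applying \cite[Thm.~1.2]{BCHM} to the klt pair
$(A^{\min},\varepsilon\bD)$, we find that $\bA$ exists and is normal, that
$A^{\min}\dashrightarrow\bA$ extracts no divisor, and that the closure of $D$ in
$\bA$ is $\Q$-Cartier and $p$-ample. A generator of $\omega_{A^{\min}}$ then
generates $\omega_{\bA}$ and is regular on a resolution. So $\bA$ is Gorenstein
with canonical singularities.

\subsection{Pfaffian representations of smooth cubics}\label{smoothcubics}

Let $U_0\subset S^3V^*$ be the set of smooth cubics, and let $J^2\to U_0$ be the
family of the $J^2(X)$. The sums of two lines form a prime divisor $D\subset J^2$.
For $F\in U_0$, taking cokernels identifies the $SL(W)$-orbits of matrices with
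Pfaffian $F$ with the instanton bundles of charge two \cite{Be1,Be2}. The second
Chern class identifies these bundles with the points of $J^2(X)\setminus D$
\cite[Cor.~6.4]{Be2}.

So $c_2$ of the cokernel defines a bijective morphism
\begin{equation}\label{iso0}
\cP_0:=\Pf^{-1}(U_0)\longrightarrow J^2\setminus D ,
\end{equation}
which is an isomorphism by Zariski's main theorem. In particular
$J^2(X)\setminus D$ is affine, so $D$ is relatively ample.

\subsection*{Notation}
\begin{itemize}
\item The base field is $\C$, and varieties are irreducible.
\item For a top form $\alpha$, we write $|\alpha|^2$ for the associated positive
measure.
\item The Abel--Jacobi map of an algebraic family of one-cycles is regarded, as
usual, as a morphism of algebraic varieties.
\item $\Disc$ is the discriminant of cubic forms on $V$. It is irreducible of
degree $80$, and $\Delta$ is its zero locus.
\end{itemize}

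\section{Flatness of theta models}\label{flat}

\subsection{The volume criterion}

The link between fibre volumes and canonical singularities appears in work of Wang
\cite{Wa} and, over $p$-adic fields, of Aizenbud--Avni \cite{AA}. We prove the
version that we need.

\begin{prop}\label{volume}
Let $Z$ be a normal Gorenstein variety, with $\omega_Z$ generated by $\varpi$. Let
$h:Z\to B$ be a dominant morphism to a smooth variety with a volume form $db$.
Suppose that there is a dense Zariski open set $B^\circ\subset B$ such that
\[
v(b)=\int_{Z_b}|\varpi/db|^2
\]
is bounded on $B^\circ\cap K$ for every compact $K\subset B$. Then $h$ is flat, and
all its fibres are normal with canonical singularities.
\end{prop}

\begin{proof}
Put $n=\dim Z$ and $d=\dim B$. Let $G$ be a component of a fibre, of dimension
$e$. Embed a neighbourhood in $Z$ of a general point $z\in G$ into $\C^N$. Every
coordinate $n$-form is a holomorphic multiple of $\varpi$. So near $z$ the
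Euclidean volume of $Z$ is at most a constant times $|\varpi|^2$.

For small $r$ there are at least $c\,r^{-2e}$ disjoint balls of radius $r$ with
centres on $G$ near $z$, where $c>0$ is a constant. By Lelong's inequality, each
meets $Z$ in volume at least $c'r^{2n}$. All of them are mapped by $h$ into a ball
of radius $Cr$ about $h(z)$. Fubini's theorem gives $r^{2n-2e}=O(r^{2d})$, so
$e\le n-d$. Since $Z$ is Cohen--Macaulay, $h$ is flat. The form $\varpi/db$
generates the relative dualizing sheaf, and it does so after any base change.

Shrink $B^\circ$ so that the fibres over it are normal. Given $b\in h(Z)$, choose
a smooth pointed curve $(C,0)\to(B,b)$ with $C\setminus\{0\}$ mapping to
$B^\circ$. After a finite cover of $C$, the normalization $Z'$ of $Z_C=Z\times_BC$
has reduced special fibre.

Suppose that $Z_C$ is not normal. By (C3), $\varpi/db$ has a pole along a component
of the special fibre of $Z'$. The morphism $Z'\to C$ is smooth at a general point
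of that component, so $v$ is unbounded near $0$. This is a contradiction. Hence
$Z'=Z_C$, and $Z_b$ is reduced.

The morphism $h$ is smooth along the smooth locus of $Z_b$. By Fatou's lemma,
$\varpi/db$ is $L^2$ on that locus, and we conclude by (C3).
\end{proof}

\subsection{The flatness criterion: a symplectic formulation}

Let $(A,D)$ and $T_0\subset T$ be as in Section \ref{theta}, and let $g$ be the
relative dimension of $A$. Suppose that we are also given:
\begin{itemize}
\item a smooth surjective morphism $T\to B$ of relative dimension $g$, where $B$
is a smooth variety with a volume form $db$;
\item a flat projective family $\cS\to B$ of K3 surfaces with Du Val singularities
and smooth general fibre, with a generator $\eta$ of $\omega_{\cS/B}$;
\item a rational section $\sigma$ of $\Omega^2_{A/B}$.
\end{itemize}
Put $\varpi=\sigma^g\wedge db$.

\begin{thm}\label{criterion}
Assume the following.
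\begin{enumerate}
\item[(a)] The form $\sigma$ restricts to zero on the general fibre of $A\to T_0$,
and $\varpi$ generates $\omega_A$.
\item[(b)] There are a dominant generically finite morphism $A'\to A$, morphisms
$q_1,\dots,q_N:A'\to\cS$ over $B$ and numbers $m_i\in\Q$ such that $\sigma$ pulls
back to $\sum m_iq_i^*\eta$.
\item[(c)] For every prime divisor $\Gamma\subset T\setminus T_0$, some birational
model of $A$ over $T$ has a prime divisor dominating $\Gamma$ along which $\varpi$
has order $\le0$.
\end{enumerate}
Then the theta model $p:\bA\to T$ exists and is flat. The variety $\bA$ has
canonical singularities, $\varpi$ generates $\omega_{\bA}$, and $\bD$ is
$\Q$-Cartier and $p$-ample.
\end{thm}

\begin{proof}
\emph{Step 1: the volumes are locally bounded.}
Replace $A'$ by a smooth birational model, projective over $B$, on which the $q_i$
are still morphisms, and put $q=(q_1,\dots,q_N)$. Let $\delta$ be the degree of
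$A'$ over $A$. Over a dense open set $B^\circ$, the families $A'$ and $\cS$ are
smooth and $A'_b\dashrightarrow A_b$ is generically finite of degree $\delta$. Up
to a constant factor we then have, for $b\in B^\circ$,
\begin{equation}\label{vol}
v(b):=\int_{A_b}|\sigma^g|^2
=\frac1\delta\,\big\langle q_*[A'_b],(a_b\bar a_b)^g\big\rangle,
\qquad a_b=\sum m_i\,\mathrm{pr}_i^*[\eta_b]\in H^2(S_b^N,\C).
\end{equation}

Take $\cS'\to B'$ as in (C4). The form $\eta$ is holomorphic on the fibres of
$\cS'$, so $a_b$ extends continuously to $B'$. The homology class $q_*[A'_b]$ is a
flat section of a local system on $B'$, defined outside a proper analytic subset.
It therefore extends to a flat section on $B'$. So \eqref{vol} extends
continuously to $B'$, and $v$ is locally bounded on $B$ in the sense of
Proposition \ref{volume}.

\medskip
\emph{Step 2: the canonical class is trivial.}
By Step 1 and Fubini's theorem, $\varpi$ is locally $L^2$ on a resolution of
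$A^{\min}$. So its divisor $E$ on $A^{\min}$ is effective. By (a), $E$ lies over
$T\setminus T_0$.

Since $E$ is semiample over $T$, a multiple of $E$ is the pull-back of an effective
Cartier divisor $E'$ on a normal variety $T'$. Here $T'\to T$ is projective and
birational, and $E'$ is ample over $T$. Suppose that a component of $E'$ dominates
a divisor $\Gamma\subset T$. As $A^{\min}$ is terminal, $\varpi$ then has positive
order along every divisor dominating $\Gamma$, on every model. This contradicts
(c). So $E'$ is exceptional over $T$, and the negativity lemma gives $E'=0$.

Thus $E=0$, and Section \ref{theta} gives all the assertions except flatness.
Moreover Proposition \ref{volume} applies to the composition $h:\bA\to T\to B$. So
$h$ is flat, and its fibres are normal of pure dimension $2g$ with canonical
singularities.

\medskip
\emph{Step 3: every fibre of $h$ is symplectic.}
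Let $Z^\circ\subset\bA$ be the open set where $h$ is smooth. We claim that $\sigma$
is a regular section of $\Omega^2_{Z^\circ/B}$. With $B'$ as in (C4), it suffices to
prove this on the manifold $Z'=Z^\circ\times_BB'$.

The function field of $A'$ defines a finite normal cover $Z''\to Z'$, and the $q_i$
define meromorphic maps $Z''\dashrightarrow\cS'$. These are holomorphic outside
codimension two, because $\cS'$ is proper over $B'$. Near a general point of a
divisor of $Z'$, each sheet of the cover has the form
$(w_1,w_2,\dots)\mapsto(w_1^e,w_2,\dots)$. Lift $\eta$ locally to an absolute
two-form. By (b), the pull-back of $\sigma$ to such a sheet is represented by a
holomorphic two-form. Its average under $\mu_e$ descends to a holomorphic form on
$Z'$ that represents $\sigma$. This proves the claim.

The form $\sigma$ is relatively closed by (b), and it is nondegenerate on $Z^\circ$
by Step 2. So it restricts to a symplectic form on the smooth locus of every fibre
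of $h$. By (a), the fibrewise Poisson bracket of two functions pulled back from $T$
vanishes generically, hence on all of $Z^\circ$.

\medskip
\emph{Step 4: the fibres of $p$ have dimension $g$.}
Here we adapt Matsushita's argument \cite{Mat}. Let $T_1$ be a connected component
of a fibre of $T\to B$, and put $Z=p^{-1}(T_1)$. The fibres of $p$ are connected,
so $Z$ is connected. It is normal, hence irreducible. The general fibre of
$Z\to T_1$ therefore has dimension $g$. It is coisotropic by Step 3, so it is
Lagrangian.

Let $\pi:\widetilde Z\to Z$ be the functorial resolution. By (C1), $\sigma$ extends
to a closed regular form $\tilde\sigma$ on $\widetilde Z$. Since $Z$ has rational
singularities and $\omega_Z\simeq\cO_Z$, the sheaf
\[
R^2(p\pi)_*\cO_{\widetilde Z}\simeq R^2p_*\cO_Z\simeq
R^2(p\pi)_*\omega_{\widetilde Z}
\]
is torsion free by (C5). The Dolbeault class of the conjugate of $\tilde\sigma$
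defines an analytic section of this sheaf. The section vanishes at general points,
so it is zero. By Hodge theory, $\tilde\sigma$ pulls back to zero on every smooth
projective variety that maps into a fibre of $p\pi$.

Next, $\ker\tilde\sigma_z\subset\ker d\pi_z$ for every $z\in\widetilde Z$. Indeed,
let $a$ be a regular function near $\pi(z)$. By (C2) its Hamiltonian vector field
lifts to a field $\xi$ on $\widetilde Z$, and $d(a\circ\pi)=\iota_\xi\tilde\sigma$
vanishes on $\ker\tilde\sigma_z$.

Now let $G$ be a component of a fibre of $Z\to T_1$. Choose a closed subvariety of
$\widetilde Z$ that maps generically finitely onto $G$. Its tangent space at a
general point $z$ is isotropic and meets $\ker\tilde\sigma_z$ trivially. Hence
$\dim G\le\frac12\operatorname{rk}\tilde\sigma_z\le g$.

So $p$ is equidimensional. Since $\bA$ is Cohen--Macaulay and $T$ is smooth, $p$ is
flat.
\end{proof}

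\section{Intermediate Jacobians of singular Fano threefolds}\label{fano}

In this section we prove Theorem \ref{main}, together with the assertions of
Theorem \ref{pfaff} that do not involve $\cP$. We first construct the morphism
$T\to B$ of Theorem \ref{criterion}, and then check (a), (b) and (c).

\subsection{Deformations of admissible threefolds}

For a Fano threefold $X$ with canonical singularities, the Chern class map
$\NS(X)_\C\to H^1(X,\Omega_X)$ is injective, as one sees on a resolution. So
$\rho(X)\le h^1(\Omega_X)$, and for admissible $X$ the Chern classes span
$H^1(\Omega_X)$. Recall that on a normal lci variety the sheaf of differentials is
torsion free, and that it is reflexive if the singular locus has codimension at
least three.

\begin{lem}\label{examples}
Gorenstein terminal Fano threefolds are admissible. So are Fano threefolds with
canonical singularities that are complete intersections in $\PP^n$.
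\end{lem}

\begin{proof}
In the first case $X$ has isolated hypersurface singularities, and it is
smoothable by Namikawa \cite{Na}. Let $\pi:\widetilde X\to X$ be a resolution. By
reflexivity and (C1) we have $\Omega_X=\pi_*\Omega_{\widetilde X}$. So
$H^1(\Omega_X)$ is the kernel of
\[
\NS(\widetilde X)_\C=H^1(\Omega_{\widetilde X})\longrightarrow
H^0(R^1\pi_*\Omega_{\widetilde X}).
\]
A class in this kernel has degree zero on all contracted curves. As $X$ has
rational singularities, such a class comes from $\NS(X)_\C$ \cite[12.1.4]{KM1}.

In the second case $X$ is clearly smoothable, and $H^i(\cO_X(k))=0$ for $i=1,2$ and
all $k$. The conormal and Euler sequences give $h^1(\Omega_X)=1$.
\end{proof}

On a Gorenstein canonical Fano threefold $X$, a general $S\in|-K_X|$ is a K3
surface with Du Val singularities \cite{Re,Am}. It is smooth if $X$ is smooth
\cite{Sh}. The vanishing of $\Ext^2$ below follows Namikawa's argument \cite{Na}.

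\begin{lem}\label{stack}
Let $X$ be admissible. Then $\Hom(\Omega_X,\omega_X)=0$ and
$\Ext^2(\Omega_X,\cO_X)=0$. The admissible threefolds form a smooth algebraic stack
$\fF$, in which the smooth ones are dense. The number $g=h^2(\Omega_X)$ is locally
constant on $\fF$.
\end{lem}

\begin{proof}
A resolution of $X$ has $h^i(\cO)=0$ for $i>0$, so it has no nonzero regular one-
or two-forms. By (C1) we get $H^0(\Omega_X)=0$ and $\Hom(\Omega_X,\omega_X)=0$.
Dually, $H^3(\Omega_X)=0$.

Let $S\in|-K_X|$ be general. In the same way $H^0(\Omega_S)=0$, so the conormal
sequence gives $H^0(\Omega_X|_S)=0$. If a line bundle $L$ is numerically trivial on
$S$, then $L\cdot S^2=L^2\cdot S=0$, and $L$ is numerically trivial by the Hodge
index theorem. Since Chern classes span $H^1(\Omega_X)$, the restriction
$H^1(\Omega_X)\to H^1(\Omega_X|_S)$ is injective. Therefore
$H^1(\Omega_X(-S))=0$. This group is dual to $\Ext^2(\Omega_X,\cO_X)$, so the
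deformations of $X$ are unobstructed.

In a family of reduced lci varieties the sheaf of relative differentials is flat,
by the conormal sequence. Line bundles on $X$ extend to any nearby fibre $X'$,
because $H^2(\cO_X)=0$. They stay numerically independent, because the form
$L\cdot L'\cdot K_X$ on $\NS(X)$ is nondegenerate. By semicontinuity,
\[
\rho(X)\le\rho(X')\le h^1(\Omega_{X'})\le h^1(\Omega_X)=\rho(X).
\]
The versal base is smooth and contains a smoothing, so $X'$ is smoothable. Hence
admissibility is an open condition and $h^1(\Omega)$ is locally constant. Since
$\chi(\Omega)$ is locally constant, so is $h^2(\Omega)$.
\end{proof}

For a cubic $X$ we have $H^1(T_{\PP^4}|_X)=0$. So $U\to\fF$ is smooth, and the
cubics form an open substack of $\fF$.

\begin{lem}\label{chart}
The stack $\fF$ is covered by smooth morphisms $T\to\fF$, given by families
$f:\cX\to T$, with the following additional data:
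\begin{itemize}
\item a morphism $T\to B$, a family $\cS\to B$ and a form $\eta$ as in Theorem
\ref{criterion};
\item an embedding of $\cS_T=\cS\times_BT$ in $\cX$ as a relative anticanonical
divisor.
\end{itemize}
Moreover, let $\Theta$ be the generator of $\omega_{\cX/T}(\cS_T)$ with residue
$\eta$. Then the Kodaira--Spencer map, contraction with $\Theta$ and Serre duality
give an isomorphism of vector bundles
\[
\kappa:T_{T/B}\xrightarrow{\ \sim\ }(R^2f_*\Omega_{\cX/T})^\vee .
\]
\end{lem}

\begin{proof}
Consider the stack of pairs $(X,S)$, where $X$ is admissible and $S\in|-K_X|$ has
Du Val singularities. It is open in a projective bundle over $\fF$, and it surjects
onto $\fF$. The surface $S$ has no nonzero vector fields, and its ideal sheaf $I_S$
is isomorphic to $\omega_X$. So the infinitesimal automorphisms of $(X,S)$ lie in
$\Hom(\Omega_X,I_S)=0$. Thus the stack of pairs is smooth and Deligne--Mumford.

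It maps to the Deligne--Mumford stack of polarized K3 surfaces with Du Val
singularities. Choose compatible affine \'etale charts $T\to B_1$ of these two
stacks, with $T$ connected. At a point $(X,S)$, the kernel of the differential
consists of the first order deformations of $X$ that contain the constant
deformation of $S$. This space is
\[
\Ext^1(\Omega_X,I_S)\simeq\Ext^1(\Omega_X,\omega_X)\simeq H^2(\Omega_X)^\vee .
\]
It has constant dimension $g$, so $T\to B_1$ has constant rank.

A small neighbourhood in $T$ therefore maps submersively onto a smooth analytic
branch of the closure of the image. Hence $T$ maps smoothly onto a smooth open
subset $B$ of the normalization of that closure. After shrinking, $db$ and $\eta$
exist. Finally, $R^2f_*\Omega_{\cX/T}$ is locally free and commutes with base
change by Lemma \ref{stack}, and $\kappa$ is bijective at every point by the
displayed formula.
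\end{proof}

\subsection{The symplectic form}

Fix a chart as in Lemma \ref{chart}, and let $T_0\subset T$ be the locus of smooth
threefolds. We treat two cases at once.
\begin{itemize}
\item $A\to T_0$ is the family $J$ of intermediate Jacobians, and $D$ is the sum of
the $2^{2g}$ symmetric theta divisors.
\item The threefolds are cubics, $A=J^2$, and $D$ is the divisor of sums of two
lines.
\end{itemize}
In both cases the tangent space to a fibre of $A\to T_0$ is $H^2(X,\Omega_X)$. We
now recover the integrable system of \cite{IMan,Mar} from Mumford's two-form on
zero-cycles \cite{Mu1}.

\begin{lem}\label{form}
There is a form $\sigma$ satisfying (a) and (b) of Theorem \ref{criterion}. Up to a
constant, $\sigma^g$ is the trivialization of $\omega_{A/B}$ defined by
$\det\kappa$.
\end{lem}

\begin{proof}
The Abel--Jacobi map of a smooth Fano threefold is surjective \cite{BS}. By the
moving lemma, each point of $A$ is the class of a one-cycle with no component in
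$S$. Such cycles are parametrized by countably many varieties, and one of these
dominates $A$.

After cutting down, shrinking and passing to a finite cover, we obtain a Galois
\'etale cover $A'$ of an open subset of $A$ with the following data. There are
smooth projective families of curves $\mathcal C_j\to A'$, morphisms
$c_j:\mathcal C_j\to\cX$ over $T$ and integers $n_j$, such that $A'\to A$ is the
Abel--Jacobi map of $\sum n_jc_{j*}\mathcal C_j$. Moreover each $c_j^*\cS_T$ is a sum
of disjoint sections with multiplicities.

Each of these sections gives a morphism $q_i:A'\to\cS$. Let $m_i$ be its
multiplicity times $n_j$, and put $\tau=\sum m_iq_i^*\eta$. At a general point of
$A'$, let $u$ be tangent to the fibre over $T$ and $v$ tangent to the fibre over
$B$. We claim that
\begin{equation}\label{pairing}
\tau(u,v)=c_0\,\langle u,\kappa(v)\rangle
\end{equation}
for a universal constant $c_0\ne0$. On the right, $u$ and $v$ stand for their
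images in $H^2(X,\Omega_X)$ and in $T_{T/B}$.

Both sides are additive in the cycle, so we consider a single curve $c:C\to X$. Let
$N=c^*T_X/T_C$. The vector $u$ gives a section of $N$. The vector $v$ gives a first
order deformation of $X$ that keeps $S$ constant. Trivialize it on open sets $X_a$,
by trivializations that are the identity on $S$. They differ by a cocycle
$\theta_{ab}$ in $T_X(-S)$, and $\iota_{\theta_{ab}}\Theta$ represents
$\kappa(v)\in H^1(\Omega_X^2)$. In these trivializations, the deformation of $c$
gives local sections $v_a$ of $N$ with $v_b-v_a=\theta_{ab}$.

Consider the meromorphic one-forms
\[
\phi_a=\Theta(u,v_a,dc(\,\cdot\,))
\]
on the open sets $c^{-1}(X_a)$. Their differences form a holomorphic cocycle. By
Griffiths' formula for the differential of the Abel--Jacobi map, its class in
$H^1(\omega_C)=\C$ is $\langle u,\kappa(v)\rangle$, up to a universal constant. This
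class is also, up to a universal constant, the sum of the residues of the $\phi_a$.

Let $x\in c^{-1}(S)$ have multiplicity $m$, and let $q$ be the corresponding map to
$S$. Near $c(x)$ write $\Theta=\frac{dz}{z}\wedge\beta$, where $S=\{z=0\}$ and
$\beta|_S=\eta$. The multiplicity $m$ is constant in the family, so there is a
local coordinate $\zeta$ on the deformed curves with $z\circ c=\zeta^m$. With this
coordinate, $u$ and $v_a$ have representatives that are annihilated by $dz$ and
whose values at $x$ are $dq(u)$ and $dq(v)$. The residue of $\phi_a$ at $x$ is
therefore $m\,\eta(dq(u),dq(v))$. This proves \eqref{pairing}.

The average of $\tau$ under the Galois group descends to a rational form $\sigma$
on $A$. It satisfies (b) and \eqref{pairing}. Taking $v$ tangent to a fibre over
$T$ shows that these fibres are isotropic. So $\sigma^g$ is determined by the
pairing \eqref{pairing}, and it is a nonzero constant times $\det\kappa$. This gives
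(a).
\end{proof}

\begin{lem}\label{boundary}
Condition (c) of Theorem \ref{criterion} holds.
\end{lem}

\begin{proof}
Let $\cO$ be the local ring of $T$ at $\Gamma$, and suppose first that $A=J$. Let
$\cN$ be the N\'eron model of $J$ over $\cO$. Choose a totally ramified cyclic
extension $\cO'$ of $\cO$ over which there is a semistable model
$f':\cX'\to\Spec\cO'$ mapping to $\cX$. Let $\cN'$ be the N\'eron model over $\cO'$.

Pull-back of forms gives a map
\[
R^2f_*\Omega_{\cX/T}\otimes\cO\longrightarrow R^2f'_*\Omega^1_{\cX'/\cO'}(\log).
\]
The target is the graded piece $\mathrm{Gr}^1_F$ of Deligne's canonical extension
of $H^3$ \cite{St}. For a semiabelian degeneration this graded piece is $\Lie\cN'$
\cite[Ch.~VI]{FC}. The image of the map consists of Galois invariant sections. By
Edixhoven \cite[Thm.~4.2]{Ed}, $\cN$ is the fixed locus of the Galois group in the
Weil restriction of $\cN'$. So the invariant part of $\Lie\cN'$ is $\Lie\cN$.

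Consequently a local frame $\xi_1,\dots,\xi_g$ of $R^2f_*\Omega_{\cX/T}$ gives
regular invariant vector fields on $\cN$. Let $dt$ be a local volume form on $T$. By
Lemmas \ref{chart} and \ref{form}, the relative form $\varpi/dt$ takes a unit value
on $\xi_1\wedge\dots\wedge\xi_g$. Hence $\varpi$ has order $\le0$ along the special
fibre of $\cN$.

Now let $A=J^2$. A general point of $\Gamma$ is a cubic with one node. A line in its
smooth locus has normal bundle $\cO^{\oplus2}$ or $\cO(1)\oplus\cO(-1)$, so it
deforms with the cubic. Thus $J^2\simeq J$ after an \'etale base change near that
point. Such a base change does not affect orders of vanishing.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}

The pair $(J,D)$ is defined over the dense open substack of $\fF$ of smooth
threefolds. By Lemmas \ref{chart}, \ref{form} and \ref{boundary}, Theorem
\ref{criterion} applies on a smooth cover of $\fF$. So the theta model $\bJ\to\fF$
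exists. It is flat with connected fibres of pure dimension $g$, its total space is
Gorenstein and canonical, and $\bD$ is $\Q$-Cartier and relatively ample.

On each chart, $\varpi/dt$ generates $\omega_{\bJ/T}$ and takes a unit value on
$\xi_1\wedge\dots\wedge\xi_g$. So the natural isomorphism
$\omega_{J/T_0}\simeq p^*\det(R^2f_*\Omega_{\cX/T})^\vee$ extends over $T$, and hence
over $\fF$.

For an arbitrary family of admissible threefolds, we pull $\bJ$ back along the
classifying morphism to $\fF$. This gives (1) and (2). For a versal family the
classifying morphism is smooth, which gives (3). \qed

\medskip
The same proof constructs $\bJ^2$, with the same properties, over the open substack
of cubics and hence over $U$.

\section{Pfaffian representations of canonical cubics}\label{canonical}

In this section we complete the proof of Theorem \ref{pfaff}. We have to extend the
isomorphism \eqref{iso0} across the discriminant. We show that each side has a
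single divisor over $\Delta$, and we identify the two divisors by the order of a
volume form.

Let $U_1\subset U$ be the open set of cubics that are smooth or have a single
ordinary node. The monodromy around $\Delta$ is the transvection in a primitive
vanishing cycle. So $J$ extends over $U_1$ by Mumford's rank one degenerations. The
result is a flat projective family $J_1\to U_1$ with smooth total space and integral
fibres (\cite{Mu2}; see \cite[\S8.5.2]{DM} and \cite[\S1]{LSV}).

\begin{lem}\label{mumford}
Over $U_1$ we have $\bJ=J_1$, and $\bJ^2$ is \'etale locally isomorphic to $J_1$.
\end{lem}

\begin{proof}
The canonical class of $J_1$ is trivial on the generic fibre, and the fibres are
integral. So it is relatively trivial, and $J_1$ is a minimal model.

The monodromy is Zariski dense in the symplectic group, so the geometric generic
fibre has Picard number one. A divisor that is ample on it is therefore numerically
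proportional there to a relatively ample divisor. The same holds on every fibre, by
the Hodge index theorem on an integral variety and the constancy of intersection
numbers. So $J_1$ is the theta model for any polarizing divisor, even after an
\'etale base change. Finally, $J^2\simeq J$ \'etale locally on $U_1$, as in Lemma
\ref{boundary}.
\end{proof}

By this lemma and flatness, the preimage of $\Delta$ in $\bJ^2$ is a prime divisor
$\Delta_J$.

\begin{lem}\label{weight}
The sheaf $\omega_{\bJ^2}$ has a generator $\varpi$ that is homogeneous of degree
$25$ under $F\mapsto\lambda F$.
\end{lem}

\begin{proof}
Let $I=(F)$ be the ideal of the universal cubic $\cX\subset U\times\PP^4$. We have
$H^i(\Omega_{\PP^4}|_X)=0$ for $i=2,3$, and $\cO_{\PP^4}(-3)$ has no cohomology.
The conormal sequence and the sequence $0\to I^2\to I\to I/I^2\to0$ give
\begin{equation}\label{hodge}
R^2f_*\Omega_{\cX/U}\simeq R^3f_*(I/I^2)\simeq R^4\mathrm{pr}_{U*}I^2 .
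\end{equation}
The last bundle has a frame $F^2e_1,\dots,F^2e_5$, where the $e_i$ are a basis of
$H^4(\cO_{\PP^4}(-6))$. By Section \ref{proofmain}, $\omega_{\bJ^2/U}$ has a
generator of degree $-10$. We multiply it by the constant volume form on $S^3V^*$,
which has degree $35$.
\end{proof}

Let $R=\C[\cM]^{SL(W)}$, graded by the degree in $M$. As $SL(W)$ is connected and
has no nontrivial characters, $R$ is factorial. It has rational singularities by
Boutot's theorem \cite{Bo}.

\begin{lem}\label{units}
The units on $\cP_0$ are the functions $c\,(\Disc\circ\Pf)^k$ with $c\in\C^*$ and
$k\in\mathbb Z$. The element $\Disc\circ\Pf\in R$ is irreducible, and its zero locus
$\Delta_\cP$ dominates $\Delta$.
\end{lem}

\begin{proof}
By \eqref{iso0}, a unit on $\cP_0$ is a rational function on $J^2$ whose divisor is a
multiple of $D$. Since $D$ is relatively ample, this multiple is zero. So the
function is a unit on $U_0$, which proves the first assertion.

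Each irreducible factor of $\Disc\circ\Pf$ is a unit on $\cP_0$, hence a positive
power of $\Disc\circ\Pf$ up to a scalar. So $\Disc\circ\Pf$ is irreducible. Finally,
every cubic threefold has a Pfaffian representation \cite{Co2}, so $\Delta_\cP$ maps
onto $\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pfaff}]
By \eqref{iso0}, we may regard the form $\varpi$ of Lemma \ref{weight} as a generator
of $\omega_{\cP_0}$. It has degree $75$ in $M$. Let $\varpi_R$ be a homogeneous
generator of $\omega_\cP$. Since $R$ is positively graded with rational
singularities, $\deg\varpi_R>0$ \cite{Wat}. By Lemma \ref{units},
\[
\varpi=c\,(\Disc\circ\Pf)^k\,\varpi_R,\qquad 75=240k+\deg\varpi_R .
\]
Hence $k\le0$.

The integer $k$ is the order of $\varpi$ along $\Delta_\cP$. The valuation of
$\Delta_\cP$ has a centre on $\bJ^2$, and this centre dominates $\Delta$. Over $U_1$
the variety $\bJ^2$ is smooth and $\varpi$ is a volume form, so $\varpi$ has positive
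order along every exceptional divisor. The centre is therefore a divisor, and it
must be $\Delta_J$.

So $\Delta_\cP$ and $\Delta_J$ define the same valuation. The varieties $\Pf^{-1}(U)$
and $\bJ^2\setminus\bD$ are normal and affine over $U$. In both, the complement of
$\cP_0$ is the prime divisor with this valuation. Hence their structure sheaves have
the same direct image on $U$, and the two varieties are isomorphic.

Taking invariants commutes with base change, so the fibre of $\cP$ over $F$ is
$\{M:\Pf(M)=F\}\git SL(W)$. This gives the last assertion.
\end{proof}

\section{Pfaffian representations of non-canonical cubics}\label{noncanonical}

We now prove Theorem \ref{sharp}. We first describe the complement of $U$, and then
find fibres of excess dimension over each of its pieces.

\begin{lem}\label{three}
A cubic $F\notin U$ is reducible, or is singular along a plane, or depends on only
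three variables.
\end{lem}

\begin{proof}
Suppose that $X=\{F=0\}$ is of none of these types. A general plane section is an
integral cubic curve, so it has at most one singular point. A two-dimensional
singular locus would therefore contain a plane. Hence $X$ is normal.

A general hyperplane section is then a normal cubic surface. It has Du Val
singularities or is a cone over a smooth plane cubic \cite{BW}. In the second case
$X$ would have a curve of triple points, and $F$ would depend on three variables. So
the section has Du Val singularities, and the cone over it is canonical. Since $X$
degenerates isotrivially to this cone, $X$ is canonical by (C1).
\end{proof}

The cubics of these three types are non-canonical, GIT unstable and have
non-isolated singularities. This justifies the description of $U$ in the
introduction.

\begin{prop}\label{excess}
Over a general cubic of each of the three types, the fibre of $\Pf:\cP\to S^3V^*$ has
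dimension at least $6$.
\end{prop}

\begin{proof}
Recall that for a representation of a connected semisimple group, the dimension of
the quotient is the codimension of a general orbit.

For the first two types, write
\[
M=\begin{pmatrix}M_1&M_2\\-M_2^t&M_3\end{pmatrix},\qquad
\lambda(t)=\operatorname{diag}(t^{-2},t^{-2},t,t,t,t),
\]
where $M_1$ has size $2$ and $M_3$ has size $4$. Then $\lambda$ acts on $M_1,M_2,M_3$
with weights $-4,-1,2$.

Let $K$ be $\{\pm1\}$ or $\C^*$, with a given action on $V^*$. Let
$H\subset SL(W)\times K$ be the graph of $\lambda|_K$. The normalizer of $H$ is
$G\cdot H$, where $G=S(GL_2\times GL_4)$ has dimension $19$. By Luna's theorem
\cite{Lu}, the morphism $\cM^H\git G\to\cM\git(SL(W)\times K)$ is finite. Hence
$\cM^H\git G\to\cP$ is finite.

Suppose that $\cM^H$ has $(SL_2\times SL_4)$-invariants of both positive and negative
$\lambda$-weight. Taking the quotient first by $SL_2\times SL_4$ and then by the
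remaining torus, we get
\begin{equation}\label{bound}
\dim\cM^H\git G\ge\dim\cM^H-19 .
\end{equation}

\begin{itemize}
\item \emph{Reducible cubics.} Let $K=\{\pm1\}$ fix $x_0$ and change the signs of
$x_1,\dots,x_4$. Then $M\in\cM^H$ means that $M_1$ and $M_3$ are constant matrices
times $x_0$, and that $M_2$ is linear in $x_1,\dots,x_4$. So $\dim\cM^H=39$. The
Pfaffians of $M_1$ and $M_3$ have opposite weights, so \eqref{bound} holds.

The Pfaffian of $M$ lies in the $11$-dimensional space of cubics
$x_0(ax_0^2+q(x_1,\dots,x_4))$. If $M_1$ and $M_3$ are nondegenerate, $q$ is an
arbitrary sum of four products of linear forms. So a general cubic in this space
occurs, and its fibre has dimension at least $20-11=9$. A general reducible cubic
is equivalent to such a cubic.

\item \emph{Cubics singular along a plane.} Let $K=\C^*$ act with weights
$(1,1,-2,-2,-2)$. Then $M\in\cM^H$ means that $M_1=0$, that $M_2$ is linear in
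$x_0,x_1$, and that $M_3$ is linear in $x_2,x_3,x_4$. So $\dim\cM^H=34$. The
determinant of the $4\times4$ matrix of coefficients of $M_2$ and the coefficients
of $\Pf(M_3)$ have opposite weights, so \eqref{bound} holds.

The Pfaffian of $M$ lies in the $9$-dimensional space of cubics
$x_0^2\ell_0+x_0x_1\ell_1+x_1^2\ell_2$ with $\ell_i\in\langle x_2,x_3,x_4\rangle$.
All of them occur, with $M_2=(x_0I_2\ \ x_1I_2)$. The fibres have dimension at least
$15-9=6$. A general cubic singular along a plane is equivalent to such a cubic.

\item \emph{Cubics in three variables.} For a subspace $L\subset V^*$, let
$\cP(L)\subset\cP$ be the closed subvariety given by the matrices with entries in
$L$. A projection of $V^*$ onto $L$ that maps $L'$ into $L\cap L'$ shows that
$\cP(L)\cap\cP(L')=\cP(L\cap L')$.

Let $\dim L_0=3$, and let $F\in S^3L_0$ be general. Write $F$ as a $3\times3$
determinant of linear forms. This gives a Pfaffian representation whose cokernel is a
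sum of two line bundles of degree three on the plane cubic. Its stabilizer embeds in
the automorphism group of the cokernel, so it has dimension at most $4$. Hence
$\dim\cP(L_0)\le45-31=14$, and the fibre of $\cP(L_0)$ over $F$ has dimension at most
$4$.

For each four-dimensional $L\supset L_0$ we have $\dim\cP(L)\ge60-35=25$ and
$\dim S^3L=20$. So the fibre of $\cP(L)$ over $F$ has a component of dimension at
least $5$. These components are not contained in $\cP(L_0)$, so they are distinct for
distinct $L$. There are infinitely many $L$, so the fibre of $\cP$ over $F$ has
dimension at least $6$. \qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
The map $\Pf$ is flat over $U$ by Theorem \ref{pfaff}. An open set $U'\not\subset U$
contains a general cubic of one of the three types of Lemma \ref{three}. By
Proposition \ref{excess}, $\Pf$ is not flat over $U'$.

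Suppose that an extension of $\bJ^2$ as in the statement exists over some
$U'\supsetneq U$. The complement of $\bD$ in it is normal, and it is affine and flat
over $U'$. In this complement the preimage of $U'\setminus U$ has codimension at least
two, by flatness. The same holds in $\Pf^{-1}(U')$, by Lemma \ref{units}. The two
varieties agree over $U$, so they are isomorphic. This contradicts the first part.
\end{proof}

\section{Appendix: hyperplane sections of cubic fourfolds}

Let $Y\subset\PP^5$ be a smooth cubic fourfold, and put $P=(\PP^5)^\vee$. The
hyperplane sections of $Y$ have isolated singularities, so they are admissible. Let
$Z^0_Y\to P$ and $Z^2_Y\to P$ be the pull-backs of $\bJ$ and $\bJ^2$. Their fibres over
a hyperplane $H$ are $\bJ(Y\cap H)$ and $\bJ^2(Y\cap H)$, which do not otherwise depend
on $Y$.

\begin{cor}
For every smooth cubic fourfold $Y$, the varieties $Z^0_Y$ and $Z^2_Y$ are projective
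symplectic varieties. Each has a crepant resolution that is a hyper-K\"ahler manifold
of OG10 type.
\end{cor}

\begin{proof}
Let $Z$ be one of the two. It is flat over $P$ with Gorenstein fibres. The hyperplanes
with sections in $U_1$ form an open set whose complement has codimension at least two.
Over this set $Z$ is smooth, by Lemma \ref{mumford} and because $P$ meets the
discriminant transversally there. So $Z$ is normal.

We apply \eqref{hodge} on the universal hyperplane and obtain
\[
R^2f_*\Omega_{\cX/P}\simeq\ker\big(\cO_P(-1)^{\oplus6}\to\cO_P\big)=\Omega_P .
\]
By Section \ref{proofmain}, it follows that $\omega_Z\simeq\cO_Z$.

The variety $Z$ is birational to a hyper-K\"ahler manifold of OG10 type, by
\cite{Sa1} for $Z_Y^0$ and by \cite{LPZ} for $Z_Y^2$. The symplectic form of that
manifold is regular on a resolution of $Z$. Its fifth power is a nonzero section of
$\omega_Z$, so it vanishes nowhere on the smooth locus. Hence $Z$ is a symplectic
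variety.

A $\Q$-factorial terminal projective symplectic variety that is birational to a
hyper-K\"ahler manifold is smooth (\cite{GLR}; see \cite[\S2]{Sa2}). So a
$\Q$-factorial terminalization of $Z$ is a crepant resolution. It is of OG10 type,
because birational hyper-K\"ahler manifolds are deformation equivalent.
\end{proof}

\end{document}
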